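\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GNP}{\mathrm{GNP}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Ordinary Primes for Toric Exponential Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{AS89}, Adolphson and Sperber estimate the $p$-adic slopes of an
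exponential sum on a torus by counting lattice points. Let $\Delta\subset\RR^n$
be an $n$-dimensional lattice polytope containing the origin. Let
$\GNP(\Delta,p)$ be the Newton polygon of the $L$-function of a general Laurent
polynomial with Newton polytope $\Delta$ in characteristic $p$. Their estimate
reads
\[ \GNP(\Delta,p)\ \geq\ \HP(\Delta), \]
where the Hodge polygon $\HP(\Delta)$ does not depend on $p$. The prime $p$ is
called \emph{ordinary} if equality holds. Adolphson and Sperber expected this
whenever $p\equiv1$ modulo the denominator $D$ of $\Delta$. Wan
\cite{Wan93,Wan04} proved their conjecture in low dimensions, disproved it for
$n\geq5$, and showed that it holds with $D$ replaced by a suitable multiple. He
then conjectured that the ordinary primes are, with finitely many exceptions,
the primes in certain congruence classes (\cite[\S1]{Wan04}, see also
\cite{Wan08}).

The decomposition theorems of Wan and of Le \cite{Le} cut $\Delta$ into
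simplices and reduce to Gauss sums. They give sufficient conditions for
ordinarity, but do not decide what happens when some of the simplices are not
ordinary. In one variable the generic polygon for large $p$ was computed by Zhu
\cite{Zhu03} and by Blache and F\'erard \cite{BF}. To our knowledge the
conjecture has remained open for general $\Delta$.

We prove Wan's conjecture for every polytope, in a stronger form (Theorem
\ref{main}). There is an abelian number field $K_0$ such that, for all large
$p$,
\[ \GNP(\Delta,p)=\HP(\Delta)\quad\Longleftrightarrow\quad
   p\text{ splits completely in }K_0 .\]
A subfield $K\subseteq K_0$ governs the limit as $p\to\infty$. If $p$ splits
completely in $K$, the two polygons differ by $O(1/p)$, and we give the exact
difference at each vertex of $\HP(\Delta)$. For all other large primes their
distance is bounded below by a positive constant. Thus $\GNP(\Delta,p)$
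converges to $\HP(\Delta)$ if and only if $K=\QQ$. A second conjecture of Wan,
studied in \cite{Zhu12}, concerns this convergence. We reduce it to the
computation of $K$ but do not prove it.

The operator we use also appears in Blickle's description of the Cartier operator on an affine
toric variety \cite[Theorem 3.2]{Blickle}. In terms of the grading by the
character lattice $M$, it keeps the degrees in $pM$ and divides them by $p$. This
rule, which also defines Dwork's operator $\psi$, refers only to the lattice. It
therefore makes sense over $\QQ$ and for any integer $q$ in place of $p$. We show
that the resulting matrices depend rationally on $q$ within a congruence class,
and we pass to $q=0$. This produces finitely many power series over $\QQ$, whose
nonvanishing decides ordinarity for all large primes at once.

These series are minors of $\Gamma$-series in the sense of \cite{GKZ}, with
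nilpotent parameters as in \cite{BH}. Their relation to Frobenius is an instance
of the Boyarsky principle \cite{Dwork83}. Hasse--Witt matrices were related to
truncated $A$-hypergeometric series in \cite{AS16}, and higher Hasse--Witt
determinants are studied in \cite{BV}. What we need about these series is proved
below.

In the last section we give an obstruction to ordinarity, which shows that $K_0$
need not be a cyclotomic field.

\subsection{Notation and conventions}

Let $M=\ZZ^n$. We fix a set $A=\{v_1,\dots,v_N\}\subset M\setminus\{0\}$ spanning
$\RR^n$, let $\Delta$ be the convex hull of $A\cup\{0\}$, and put
\[ f(a,x)=\sum_{j=1}^N a_jx^{v_j}. \]
Wan's setting is the one where $A$ consists of all nonzero lattice points of
$\Delta$, since a constant term does not affect the slopes. Let $C$ be the real
cone spanned by $A$ and $S=C\cap M$.

For $k\in\RR^N$ write $Vk=\sum k_jv_j$, $|k|=\sum k_j$ and $\|k\|=\sum|k_j|$.
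Inequalities, integer parts $\fl{k}$ and fractional parts $\{k\}$ are taken
componentwise, and $k!=\prod k_j!$. The \emph{weight} of $u\in C$ is
\[ w(u)=\min\{|k| : k\in\RR^N,\ k\geq0,\ Vk=u\}. \]
The denominator $D$ is the least positive integer with $Dw(S)\subseteq\ZZ$. A
\emph{level} is a number $i\in\frac1D\ZZ$ with $0\leq i\leq n$. We set
\[ S_i=\{u\in S: w(u)\leq i\},\qquad w(S_i)=\sum_{u\in S_i}w(u),\qquad
   t_i=i+\tfrac1{2D}. \]

The minor of a matrix $X$ with rows $I$ and columns $J$ is denoted by $X[I,J]$.
We normalize $\ord p=1$. The order of a power series is the infimum of the orders
of its coefficients. A prime is called large if it exceeds a bound depending only
on $A$ and on the choices made in Section \ref{triang}.

For an integer $q\geq1$ the toric Cartier operator is
\[ \psi_q\Bigl(\sum c_mx^m\Bigr)=\sum c_{qm}x^m . \]
If $g$ is supported in $S$, the matrix of $\psi_q\circ g$ on the monomials from
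$S$ has entries $[x^{qu-v}]g$, where the bracket extracts a coefficient.

\subsection{Newton and Hodge polygons}

A point $\bar a\in\FF_{p^s}^N$ is \emph{nondegenerate} if for each face of
$\Delta$ not containing $0$ the corresponding part of $f(\bar a,x)$ has no
critical point on the torus. Let $L(\bar a,Z)$ be the $L$-function of the
exponential sums of $f(\bar a,x)$ over the torus. Slopes are measured with
$\frac1s\ord$. The Hodge polygon $\HP$ is the convex polygon starting at the
origin whose slopes $\lambda$, with multiplicity, are given by
\begin{equation}\label{hodge}
 \sum_\lambda z^\lambda=(1-z)^n\sum_{u\in S}z^{w(u)} .
\end{equation}
There are $n!\operatorname{Vol}(\Delta)$ of them, and they lie in $[0,n]$.

\begin{theorem}[Adolphson--Sperber \cite{AS89}, see also \cite{Wan04}]\label{AS}
If $\bar a$ is nondegenerate, then $L(\bar a,Z)^{(-1)^{n-1}}$ is a polynomial. Its
Newton polygon lies on or above $\HP$ and has the same endpoints.
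\end{theorem}

For large $p$ a general $\bar a$ is nondegenerate. By Grothendieck's
specialization theorem the Newton polygon takes a constant value $\GNP$ on a
dense open set of such points, cf.\ \cite[\S1]{Wan04}.

It is convenient to compare polygons through their Legendre transforms. For a
sequence $P$ put $P^*(t)=\max_h(ht-P(h))$. This depends only on the lower convex
hull of $P$, and equals $\sum\max(t-\lambda,0)$, summed over the slopes of that
hull. The function
\[ \delta=\HP^*-\GNP^* \]
is nonnegative, vanishes outside $[0,n]$, and satisfies
$\max\delta=\max(\GNP-\HP)$.

\begin{lemma}\label{legendre}
Let $Q$ be a convex polygon with slopes in $\frac1D\ZZ$, exactly $h$ of which are
at most $i$. For any sequence $P\geq Q$,
\[ \min\bigl(Q^*(t_i)-P^*(t_i),\tfrac1{2D}\bigr)
   =\min\bigl(P(h)-Q(h),\tfrac1{2D}\bigr). \]
\end{lemma}
\begin{proof}
We have $Q^*(t_i)=ht_i-Q(h)$. Each slope of $Q$ is at distance at least
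$\frac1{2D}$ from $t_i$. Hence $h't_i-P(h')\leq Q^*(t_i)-\frac1{2D}$ for all
$h'\neq h$.
\end{proof}

\subsection{Dwork's matrix}

We recall the trace formula and reduce the problem to finitely many principal
minors, much as in \cite{Wan93}. Assume from now on that $p\geq2n+3$. Choose $\pi$
with $\pi^{p-1}=-p$, and a compatible system of roots of $\pi$. Dwork's function
$\exp(\pi z-\pi z^p)=\sum\theta_mz^m$ has coefficients in $\ZZ_p[\pi]$ with
$\ord\theta_m\geq m(p-1)/p^2$ \cite{Dwork62}. Modulo $z^{p^2}$ it is the
Artin--Hasse exponential of $\pi z$, so $\ord\theta_m\geq m/(p-1)$ for $m<p^2$. Put
$F=\exp(\pi f(a,x)-\pi f(a^p,x^p))$ and $\theta_k=\prod\theta_{k_j}$. For
$u,v\in S$ let
\[ \Theta(u,v)=\pi^{w(v)-w(u)}[x^{pu-v}]F
   =\sum_{k\in\NN^N,\ Vk=pu-v}\pi^{w(v)-w(u)}\theta_k\,a^k . \]

\begin{lemma}\label{estimate}
Every $k$ in this sum satisfies $|k|+w(v)\geq pw(u)$, and
\[ \ord\bigl(\pi^{w(v)-w(u)}\theta_k\bigr)\geq
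 \min\Bigl(w(u)+\frac{|k|+w(v)-pw(u)}{p-1},\ \frac{\max(p,w(u))}2\Bigr). \]
\end{lemma}
\begin{proof}
The first claim is the subadditivity of $w$. For $|k|<p^2$ the order is at least
$(|k|+w(v)-w(u))/(p-1)$, which is the first entry of the minimum. For
$|k|\geq p^2$ it is at least
\[ (|k|+w(v))\Bigl(\frac{p-1}{p^2}-\frac1{p(p-1)}\Bigr)
   \geq\frac{|k|+w(v)}{2p}\geq\frac{\max(p,w(u))}2 . \qedhere\]
\end{proof}

In particular row $u$ of $\Theta$ has order at least $\min(w(u),n+1)$. So for a
level $i$ and subsets $J,J'\subset S$ with as many elements as $S_i$,
\begin{equation}\label{minors}
 \ord\Theta[J,J']\geq
 \begin{cases} w(S_i)&\text{if }J=S_i,\\ w(S_i)+\frac1D&\text{if }J\neq S_i.\end{cases}
\end{equation}
We define
\[ \eta_i(p)=\ord\Theta[S_i,S_i]-w(S_i)\ \geq 0 . \]

Let $\hat a$ be the Teichm\"uller lift of $\bar a\in\FF_{p^s}^N$, and let
$\alpha=\Theta(\hat a^{p^{s-1}})\cdots\Theta(\hat a^p)\Theta(\hat a)$. Dwork's trace
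formula (see \cite{AS89,Wan93}) says that
\[ L(\bar a,Z)^{(-1)^{n-1}}=\prod_{m=0}^n\det(1-p^{sm}Z\alpha)^{(-1)^m\binom nm}. \]
Accordingly we introduce the function $\wt\delta$ related to $\delta$ by
\begin{equation}\label{tilde}
 \wt\delta(t)=\sum_{m\geq0}\binom{m+n-1}m\delta(t-m),\qquad
 \delta(t)=\sum_{m\geq0}(-1)^m\binom nm\wt\delta(t-m).
\end{equation}

\begin{lemma}\label{reduction}
Let $i$ be a level and $p$ large. Then
\[ \min\bigl(\wt\delta(t_i),\tfrac1{2D}\bigr)=\min\bigl(\eta_i(p),\tfrac1{2D}\bigr).\]
If $\eta_i(p)<\frac1{2D}$, then $\wt\delta\leq\eta_i(p)$ on $[i,i+\frac1D]$.
\end{lemma}
\begin{proof}
The coefficients of $\Theta[S_i,S_i]$ lie in $\ZZ_p[\pi]$ and tend to zero. For
general $\bar a$, its values at all the points $\hat a^{p^m}$ therefore have order
$w(S_i)+\eta_i(p)$. Choose such an $\bar a$ with Newton polygon $\GNP$.

Let $sP(h)$ be the order of the coefficient of $Z^h$ in $\det(1-Z\alpha)$, and let
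$W$ be the convex polygon with slopes $w(u)$, $u\in S$. The trace formula and
\eqref{hodge} give $\wt\delta=W^*-P^*$. In particular $P\geq W$.

Now let $h=\#S_i$. Up to sign, the coefficient of $Z^h$ is
\[ \sum_{J_0,\dots,J_{s-1}}\ \prod_{m=0}^{s-1}\Theta[J_{m+1},J_m](\hat a^{p^m}),
   \qquad J_s=J_0,\]
where the $J_m$ run through the subsets of $S$ of size $h$. The term with all
$J_m=S_i$ has order $s(w(S_i)+\eta_i(p))$. By \eqref{minors}, each $J_m\neq S_i$
contributes an extra $\frac1D$, which we share between the two factors in which
$J_m$ occurs. Then every factor other than $\Theta[S_i,S_i]$ counts for at least
$w(S_i)+\frac1{2D}$. It follows that
\[ \min\bigl(P(h)-W(h),\tfrac1{2D}\bigr)=\min\bigl(\eta_i(p),\tfrac1{2D}\bigr), \]
and Lemma \ref{legendre} gives the first claim. For the second, note that
$W^*(t)=ht-W(h)$ on $[i,i+\frac1D]$, while $P^*(t)\geq ht-P(h)$.
\end{proof}

\section{Cartier operator for arbitrary integers}

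In this section we interpolate the matrix of $\psi_q\circ e^f$ as a function of
$q$. We then compare its behaviour at $q=0$ with Dwork's matrix.

\subsection{Regular triangulations}\label{triang}

A \emph{circuit} is a nonzero element of $\ker V$ with minimal support. Up to
scaling there are finitely many. Call a linear form $\omega(k)=\sum\omega_jk_j$
with all $\omega_j>0$ \emph{admissible} if it vanishes on no circuit and is
positive on each circuit $l$ with $|l|>0$. A general form close to $|\cdot|$ is
admissible. We fix an admissible $\omega$.

\begin{lemma}\label{kappa}
For $u\in C$, the form $\omega$ attains its minimum on $\{k\geq0: Vk=u\}$ at a
unique point $\kappa(u)$. Moreover:
\begin{enumerate}
\item $|\kappa(u)|=w(u)$.
\item If the support of $k\geq0$ lies in that of $\kappa(u)$, then $\kappa(Vk)=k$.
\item There is an integer $\mu\geq1$ with $\mu\kappa(S)\subseteq\ZZ^N$.
\item After multiplying $\omega$ by a positive constant, we have
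$\|k-\kappa(Vk)\|\leq\omega(k-\kappa(Vk))$ for all $k\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The edges of the polyhedron $\{k\geq0: Vk=u\}$ are parallel to circuits, so the
minimum is attained at a single vertex. Along each edge leaving this vertex
$\omega$ increases, and hence $|\cdot|$ does not decrease. This proves (1). If (2)
failed, we could lower $\omega$ by moving from $\kappa(u)$ a little in the direction
$\kappa(Vk)-k$.

The vectors $v_j$ with $\kappa_j(u)>0$ are linearly independent. By (2), $C$ is
covered by finitely many simplicial cones $\sigma$, on each of which $\kappa$ is
linear and defined over $\QQ$. This gives (3). Finally, the vectors $k-\kappa(Vk)$
with $k\geq0$ and $Vk\in\sigma$ form a polyhedral cone on which $\omega$ is positive
away from $0$. So (4) follows by compactness.
\end{proof}

The cones $\sigma$ come from a regular triangulation of the facets of $\Delta$ not
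containing $0$. We take for $\mu=\mu(\omega)$ the least integer as in (3). It is a
multiple of $D$. We scale $\omega$ as in (4) and set
\[ \Lambda=\bigl\{l\in\tfrac1\mu\ZZ^N: Vl=0,\ |l|\geq0,\ \|l\|\leq\omega(l)\bigr\}. \]
This is a monoid with only finitely many elements below any given value of
$\omega$. Thus we can form rings of power series in the monomials $a^l$,
$l\in\Lambda$. We call $\omega(l)$ the \emph{degree} of $a^l$. Applying the Lemma to
$k+\kappa(v)$ gives, for $u,v\in S$ and $k\in\NN^N$,
\begin{equation}\label{inLambda}
 Vk=qu-v\quad\Longrightarrow\quad k+\kappa(v)-q\kappa(u)\in\Lambda .
\end{equation}

\subsection{Interpolation in $q$}

For $m\in\ZZ$ define a rational function of $z$ by
\[ [z]_m=\begin{cases} 1/\bigl((z+1)\cdots(z+m)\bigr)&\text{if }m>0,\\
   z(z-1)\cdots(z+m+1)&\text{if }m\leq0,\end{cases} \]
so that $[z]_0=1$. At $z\in\NN$ its value is $z!/(z+m)!$ if $z+m\geq0$, and zero
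otherwise. For vectors put $[z]_m=\prod_j[z_j]_{m_j}$. Given $v\in S$ and
$\beta\in\frac1\mu\ZZ^N\cap[0,1)^N$, let
\begin{equation}\label{Psi}
 \Psi_\beta(v;\eps)=\sum_{l}[\eps-\beta]_{\beta-\kappa(v)+l}\;a^l .
\end{equation}
Here $\eps=(\eps_1,\dots,\eps_N)$ are variables, and the sum is over those
$l\in\Lambda$ for which $\beta-\kappa(v)+l\in\ZZ^N$.

\begin{lemma}\label{interpolate}
\begin{enumerate}
\item For all $q\geq1$ and $u,v\in S$, the series
\[ g_q(u,v):=\fl{q\kappa(u)}!\;a^{\kappa(v)-q\kappa(u)}\,[x^{qu-v}]e^{f} \]
equals $\Psi_{\{q\kappa(u)\}}(v;q\kappa(u))$.
\item The coefficient of $a^l$ in $\Psi_\beta(v;\eps)$ is regular at $\eps=0$. If
$p\nmid\mu$ and $\omega(l)<p/\mu$, it lies in $\ZZ_p[[\eps]]$ for every $v\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $[x^{qu-v}]e^f=\sum a^k/k!$, summed over $k\in\NN^N$ with $Vk=qu-v$.
Substituting $l=k+\kappa(v)-q\kappa(u)$ and using \eqref{inLambda} gives (1).

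The denominator of the coefficient in (2) is a product of factors
$\eps_j+t-\beta_j$ with $t\in\ZZ$ and
\[ 0<t-\beta_j\leq l_j-\kappa_j(v)\leq\omega(l). \]
Under the stated assumption $\mu(t-\beta_j)$ is a positive integer smaller than
$p$.
\end{proof}

It is essential that the bound in (2) does not depend on $v$. We can now define
the series which control ordinarity.

\begin{definition}
Let $c\in(\ZZ/\mu)^\times$. For $u,v\in S$, let $\Gamma_c(u,v)\in\QQ[[\Lambda]]$ be
the coefficient of $\eps^{\fl{\kappa(u)}}$ in the Taylor expansion of
$\Psi_{\{c\kappa(u)\}}(v;\eps)$ at $\eps=0$. For a level $i$ put
\[ \Phi_{i,c}=\Gamma_c[S_i,S_i]. \]
Let $e_i(c)$ be the least value of $|l|$ such that $a^l$ occurs in $\Phi_{i,c}$,
with $e_i(c)=\infty$ if $\Phi_{i,c}=0$.
\end{definition}

\begin{lemma}\label{one}
The series $\Phi_{i,1}$ has constant term $1$. In particular $e_i(1)=0$.
\end{lemma}
\begin{proof}
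The constant term of $\Psi_{\{\kappa(u)\}}(v;\eps)$ is zero unless
$\{\kappa(u)\}=\{\kappa(v)\}$. In that case it is a product of monic polynomials in
the $\eps_j$, of degrees $\fl{\kappa_j(v)}$. So the constant term of $\Gamma_1(u,v)$
vanishes unless $\kappa(u)\leq\kappa(v)$, and equals $1$ for $u=v$. If $S_i$ is
ordered by weight, these constant terms form a unitriangular matrix.
\end{proof}

To obtain $\Gamma_c$ from $g_q$ we use divided differences. Let $q\equiv c$ modulo
$\mu$. Write $\kappa(u)=b+d$ with $b=\{\kappa(u)\}$ and $d=\fl{\kappa(u)}$. For integer
vectors $0\leq d'\leq d$, the point $V(b+d')$ lies in $S$. By Lemma \ref{kappa} its
image under $\kappa$ is $b+d'$, and its weight is less than $w(u)$ unless $d'=d$.
Put
\[ \Gamma^{(q)}(u,v)=\frac1{d!\,q^{|d|}}\sum_{0\leq d'\leq d}
   (-1)^{|d-d'|}\binom d{d'}\,g_q\bigl(V(b+d'),v\bigr). \]
This is a triangular operation on the rows indexed by $S_i$. Hence, with
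$\nu_i=\sum_{u\in S_i}|\fl{\kappa(u)}|$, we have for every $J$
\begin{equation}\label{rows}
 g_q[S_i,J]=q^{\nu_i}\Bigl(\prod_{u\in S_i}\fl{\kappa(u)}!\Bigr)\,\Gamma^{(q)}[S_i,J].
\end{equation}

\begin{lemma}\label{limit}
Let $p\nmid\mu$. As $q\equiv c\pmod\mu$ tends to $0$ in $\ZZ_p$, the series
$\Gamma^{(q)}(u,v)$ tends coefficientwise to $\Gamma_c(u,v)$. If $p\mid q$, the
coefficients of the two series in degrees less than $p/\mu$ are $p$-integral and
congruent modulo $p$.
\end{lemma}
\begin{proof}
By Lemma \ref{interpolate}(1), $g_q(V(b+d'),v)$ is the value of
$\Psi_{\{cb\}}(v;\eps)$ at $\eps=q(b+d')$. The divided difference above sends a
monomial $\eps^m$ to zero unless $m\geq d$. For $m\geq d$ it gives $q^{|m|-|d|}$ times
a polynomial in $b$ with integer coefficients, and this polynomial is $1$ for
$m=d$. Both claims now follow from Lemma \ref{interpolate}(2).
\end{proof}

\subsection{Comparison with Frobenius}

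Let $p\nmid\mu$, put $\OO=\ZZ_p[\pi^{1/\mu}]$, and consider the truncated ring
\[ R=\OO[[\Lambda]]\big/\bigl(\text{terms of degree}\geq p^2/\mu\bigr). \]
It is free of finite rank over $\OO$. For $\Phi=\sum\Phi_la^l$ we write
\[ \Phi(\pi a)=\sum\Phi_l\,\pi^{|l|}a^l,\qquad
   \Phi(\pi a^p)=\sum\Phi_l\,\pi^{|l|}a^{pl}, \]
and regard these as elements of $R[1/p]$. The second one involves only the terms
of $\Phi$ of degree less than $p/\mu$. Thus $\Phi_{i,c}(\pi a^p)\in R$ by Lemma
\ref{limit}.

By \eqref{inLambda}, the matrix $T(u,v)=a^{\kappa(v)-p\kappa(u)}\Theta(u,v)$ has
entries in $\OO[[\Lambda]]$. Its minors differ from those of $\Theta$ by monomials, so
they satisfy \eqref{minors}. In particular
\[ H_i=\pi^{-(p-1)w(S_i)}\,T[S_i,S_i]\in\OO[[\Lambda]],\qquad \ord H_i=\eta_i(p). \]

\begin{proposition}\label{frobenius}
For each level $i$ and each $c\in(\ZZ/\mu)^\times$ there is a nonzero
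$\rho\in\OO[1/p]$ such that
\[ \rho\,\Phi_{i,pc}(\pi a)\equiv H_i\cdot\Phi_{i,c}(\pi a^p)
   \pmod{\pi^{(p-1)/D}R}. \]
For $c=1$ one can take $\rho$ to be a unit of $\OO$.
\end{proposition}
\begin{proof}
Let $q\equiv c\pmod\mu$ be divisible by $p$. Since
$e^{\pi f(a,x)}=e^{\pi f(a^p,x^p)}F$, the relation $\psi_{pq}=\psi_q\psi_p$ gives
\[ [x^{pqu-v}]e^{\pi f(a,x)}
   =\sum_{r\in S}\,[x^{qu-r}]e^{\pi f(a^p,x)}\cdot[x^{pr-v}]F . \]
This is an identity of formal power series in $a$. Only $r\in S$ occur, because
$pr-v\in C$ forces $r\in C$. With our normalizations it reads
\[ \rho(u)\,g_{pq}(u,v)(\pi a)=\sum_{r\in S}g_q(u,r)(\pi a^p)\,T(r,v),\qquad
   \rho(u)=\pi^{(p-1)qw(u)}\frac{\fl{q\kappa(u)}!}{\fl{pq\kappa(u)}!}. \]
For real $y\geq0$ one has $\ord\fl{py}!=\fl y+\ord\fl y!$. Therefore
\[ \ord\rho(u)=qw(u)-|\fl{q\kappa(u)}|=|\{c\kappa(u)\}|. \]

Take the determinant over $u,v\in S_i$, expand the right side by the
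Cauchy--Binet formula, and apply \eqref{rows} to $q$ and to $pq$. We get
\begin{equation}\label{binet}
 \rho'\,\Gamma^{(pq)}[S_i,S_i](\pi a)=\sum_J\Gamma^{(q)}[S_i,J](\pi a^p)\;T[J,S_i],
\end{equation}
where $\rho'=p^{\nu_i}\prod_{u\in S_i}\rho(u)$. The order of $\rho'$ is
$\nu_i+\sum_{u\in S_i}|\{c\kappa(u)\}|$. It is nonnegative, and it equals $w(S_i)$
when $c=1$.

We read \eqref{binet} in $R[1/p]$, modulo elements of order at least
$w(S_i)+\frac1D$. By Lemma \ref{limit}, every $\Gamma^{(q)}[S_i,J](\pi a^p)$ lies in
$R$. So by \eqref{minors} only $J=S_i$ survives, and the right side becomes
$\Phi_{i,c}(\pi a^p)\,T[S_i,S_i]$. The left side has only finitely many
coefficients. If $q$ is divisible by a high enough power of $p$, Lemma
\ref{limit} lets us replace it by $\rho'\,\Phi_{i,pc}(\pi a)$. Now divide by
$\pi^{(p-1)w(S_i)}$.
\end{proof}

\section{Generic Newton polygons for large primes}

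Proposition \ref{frobenius} holds up to a degree which is quadratic in $p$. The
part of $H_i$ which matters has degree linear in $p$. For large primes, therefore,
the truncation loses nothing, and the Proposition can be used in both
directions.

\subsection{The principal minors}

\begin{lemma}\label{linear}
The coefficient of $a^l$ in $H_i$ has order at least $\min(1,|l|/(p-1))$. There is
a constant $B$, independent of $p$, such that this order is at least $1$ whenever
$\omega(l)>Bp$.
\end{lemma}
\begin{proof}
Let $u,v\in S_i$, and consider the term of $T(u,v)$ with exponent
$l=k+\kappa(v)-p\kappa(u)$. By Lemma \ref{estimate} its order is at least
$w(u)+\min(1,|l|/(p-1))$. If the order is less than $w(u)+1$, then $|l|<p$, and so
\[ \omega(l)\leq\omega(k+\kappa(v))\leq(|l|+pw(u))\max_j\omega_j
   \leq(n+1)p\max_j\omega_j. \]
Expanding the determinant gives the Lemma with $B=(n+1)\,\#S_n\max_j\omega_j$.
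\end{proof}

For each of the finitely many pairs $(i,c)$ with $\Phi_{i,c}\neq0$, fix a monomial
$a^{l(i,c)}$ occurring in $\Phi_{i,c}$ with $|l(i,c)|=e_i(c)$. From now on $p$ is so
large that, for all these pairs, the coefficient of this monomial is a $p$-adic
unit and
\begin{equation}\label{large}
 B+\omega(l(i,c))<\frac p\mu,\qquad \frac{e_i(c)}{p-1}<\frac1{2D}.
\end{equation}

\begin{proposition}\label{eta}
Let $p$ be large and let $c$ be its class modulo $\mu$. If $e_i(c)<\infty$, then
$\eta_i(p)=e_i(c)/(p-1)$. If $e_i(c)=\infty$, then $\eta_i(p)\geq1/D$.
\end{proposition}
\begin{proof}
By Lemma \ref{one}, $\Phi_{i,1}(\pi a^p)$ is a unit of $R$. Proposition
\ref{frobenius}, applied to the class $1$, shows that $\Phi_{i,c}(\pi a)\in R$ and
\begin{equation}\label{unit}
 H_i\equiv U\cdot\Phi_{i,c}(\pi a)\pmod{\pi^{(p-1)/D}R}
\end{equation}
for a unit $U\in R$. Since $|\cdot|\geq0$ on $\Lambda$, the right side involves only
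monomials with $|l|\geq e_i(c)$. The coefficients of $H_i$ discarded in $R$ have
order at least $1$, by Lemma \ref{linear} and \eqref{large}. Hence all
coefficients of $H_i$ with $|l|<e_i(c)$ have order at least $1/D$. This settles
the case $e_i(c)=\infty$.

Let $e_i(c)$ be finite. By Lemma \ref{linear} the remaining coefficients have
order at least $e_i(c)/(p-1)$, so $\eta_i(p)\geq e_i(c)/(p-1)$. The coefficient of
$a^{l(i,c)}$ in $\Phi_{i,c}(\pi a)\in R$ has exactly this order. So \eqref{unit}
gives the opposite inequality.
\end{proof}

\begin{proposition}\label{groups}
The following sets are subgroups of $(\ZZ/\mu)^\times$:
\[ G=\{c: e_i(c)<\infty\text{ for all }i\},\qquad
   G_0=\{c: e_i(c)=0\text{ for all }i\}. \]
\end{proposition}
\begin{proof}
Both contain $1$, so it suffices to show that they are closed under
multiplication. Let $c,c'\in G$, fix $i$, and choose a large prime $p\equiv c$. By
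Proposition \ref{eta} and the choice of $l(i,c')$, the elements
\[ \pi^{-e_i(c)}H_i\qquad\text{and}\qquad\pi^{-e_i(c')}\Phi_{i,c'}(\pi a^p) \]
of $R$ are nonzero modulo the maximal ideal of $\OO$. The lowest terms of their
reductions have degree at most $Bp$ and $p\,\omega(l(i,c'))$ respectively. The
monoid algebra of $\Lambda$ over a field is a domain, and the sum of these degrees
is less than $p^2/\mu$. So the product of the two reductions is nonzero.

Thus some monomial $a^l$ has in $H_i\cdot\Phi_{i,c'}(\pi a^p)$ a coefficient of order
\[ \frac{e_i(c)+e_i(c')}{p-1}<\frac1D . \]
By Proposition \ref{frobenius}, $a^l$ occurs in $\Phi_{i,cc'}$, and hence
$cc'\in G$. If $c,c'\in G_0$, both reductions involve only monomials with $|l|=0$
(for $H_i$ use Lemma \ref{linear}). Then so does their product, and $cc'\in G_0$.
\end{proof}

\subsection{Wan's conjecture}

Identify $(\ZZ/\mu)^\times$ with the Galois group of $\QQ(\zeta_\mu)$, and let
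$K\subseteq K_0$ be the fixed fields of $G\supseteq G_0$. A prime $p\nmid\mu$ splits
completely in $K$, or in $K_0$, exactly when its class lies in $G$, or in $G_0$.

\begin{theorem}\label{main}
The following holds for all but finitely many primes $p$. Let $c$ be the class of
$p$ modulo $\mu$.
\begin{enumerate}
\item $\GNP=\HP$ if and only if $p$ splits completely in $K_0$.
\item If $p$ splits completely in $K$, then
$0\leq\GNP-\HP\leq\max_ie_i(c)/(p-1)$. Moreover, if $i$ is a level and $h$ is the
number of slopes of $\HP$ which are at most $i$, then
\[ \GNP(h)-\HP(h)=\frac1{p-1}\sum_{0\leq m\leq i}(-1)^m\binom nm e_{i-m}(c). \]
\item If $p$ does not split completely in $K$, then
\[ \max(\GNP-\HP)\geq\frac1{2D\binom{2n}n}. \]
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose $c\notin G$. By Proposition \ref{eta} and Lemma \ref{reduction} there is a
level $i$ with $\wt\delta(t_i)\geq\frac1{2D}$. As $t_i<n+1$, formula \eqref{tilde}
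gives $\wt\delta(t_i)\leq\binom{2n}n\max\delta$. This proves (3).

Suppose $c\in G$. The same two results show, for each level $i$, that
\[ \wt\delta(t_i)=\frac{e_i(c)}{p-1},\qquad
   \delta\leq\wt\delta\leq\frac{e_i(c)}{p-1}\quad\text{on }[i,i+\tfrac1D]. \]
These intervals cover $[0,n]$, which gives the bound in (2). By \eqref{large} this
bound is less than $\frac1{2D}$. So Lemma \ref{legendre} yields
$\GNP(h)-\HP(h)=\delta(t_i)$, and the formula in (2) follows from \eqref{tilde}.

It remains to prove (1). If $c\in G_0$, then $\GNP=\HP$ by (2). If $c\notin G_0$, we
have seen in both cases above that $\wt\delta(t_i)>0$ for some $i$. Hence
$\delta\neq0$, and the two polygons differ.
\end{proof}

Part (1) contains Wan's conjecture: up to finitely many exceptions, the ordinary
primes are those whose class modulo $\mu$ lies in $G_0$.

A Galois number field is determined by almost all of its split primes. So $K$ and
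$K_0$ do not depend on $\omega$, and they lie in $\QQ(\zeta_{\mu(\omega)})$ for every
admissible $\omega$. Intersecting these fields we get:

\begin{corollary}\label{gcd}
Let $\mu_0$ be the greatest common divisor of the numbers $\mu(\omega)$, taken over
all admissible $\omega$. Then almost all primes $p\equiv1\pmod{\mu_0}$ are ordinary.
If $\mu_0=D$, the conjecture of Adolphson and Sperber holds for $A$ with finitely
many exceptions.
\end{corollary}

For example, let $A$ be the image of the standard basis in the quotient
$M\cong\ZZ^{11}$ of $\ZZ^{12}$ by the relation
\[ 5(v_1+\dots+v_7)=7(v_8+\dots+v_{12}). \]
There are two triangulations, with $\mu=5$ and $\mu=7$. Decomposing into simplices
proves ordinarity for $p\equiv1$ modulo $5$ or modulo $7$. The Corollary proves it
for all large $p$.

\section{An obstruction to ordinarity}

Corollary \ref{gcd} bounds our two fields from above. The grading by $M$ also
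gives a bound from below. Let $M_A\subseteq M$ be the subgroup generated by $A$.
The quotient $M/M_A$ is killed by $\mu$, because $S$ generates $M$. For
$\chi\in M/M_A$, let $h_i(\chi)$ be the number of elements of $S_i$ in the class
$\chi$.

\begin{proposition}\label{obstruction}
If $c\in G$, then $h_i(c\chi)=h_i(\chi)$ for all levels $i$ and all $\chi$. If
$c\in G_0$, then $c\equiv1\pmod D$. In particular
$\QQ(\zeta_D)\subseteq K_0\subseteq\QQ(\zeta_{\mu_0})$.
\end{proposition}
\begin{proof}
Suppose that $a^l$ occurs in $\Phi_{i,c}$. By \eqref{Psi} there are a permutation
$\tau$ of $S_i$ and elements $l_u\in\Lambda$ with sum $l$ such that
\[ \{c\kappa(u)\}-\kappa(\tau u)+l_u\in\ZZ^N\qquad\text{for all }u\in S_i . \]
Applying $V$ gives $\tau u\equiv cu$ modulo $M_A$, which proves the first claim.

If $c\in G_0$, we can take $|l|=0$, so that all $|l_u|$ vanish. Summing coordinates
gives $w(\tau u)\equiv cw(u)$ modulo $\ZZ$. So the multiset of weights of $S_i$
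modulo $\ZZ$ is stable under multiplication by $c$. Comparing consecutive levels
we find $(c-1)w(u)\in\ZZ$ for all $u\in S_n$. Any $u\in S$ has the same weight modulo
$\ZZ$ as $V\{\kappa(u)\}\in S_n$, and therefore $D$ divides $c-1$.
\end{proof}

To see the obstruction at work, let $M=\ZZ^6+\ZZ\cdot\frac17(1,2,4,1,2,4)$ and let
$A$ be the standard basis of $\ZZ^6$. This is a diagonal example of the kind used
by Wan, with $D=1$ and $\mu=7$. The least weight in a nonzero class
$\chi\in M/M_A=\ZZ/7$ is $2$ if $\chi$ is a square, and $4$ otherwise. So $A$
contains all nonzero lattice points of $\Delta$, and by Proposition
\ref{obstruction} the group $G$ consists of squares.

Conversely, if $c$ is a square, then $u\mapsto u'=V(\{c\kappa(u)\}+\fl{\kappa(u)})$
permutes each $S_i$. Since $\Gamma_c(u,v)=\Gamma_1(u',v)$, we get
$\Phi_{i,c}=\pm\Phi_{i,1}$. Thus $K=K_0=\QQ(\sqrt{-7})$.

\end{document}
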